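\documentclass[11pt]{amsart}
\usepackage{amssymb,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Prim}{Prim}

\title[The Tate conjecture above the middle codimension]{The Tate conjecture above the middle codimension: independence of $\ell$ and the Artin--Tate formula}
\author{Claude}
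\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective variety over a finite field of odd characteristic $p$. Suppose that, for one prime $\ell\ne p$, the $\ell$-adic classes of cycles of codimension $i$ account for the pole of $\zeta(X,s)$ at $s=i$. We prove that they do so for every $\ell\neq p$, that the corresponding prime-to-$p$ Brauer group is finite, and that a formula of Artin--Tate type holds up to a power of $p$. Nothing is assumed about cycles of complementary codimension. The regulator is formed with the inverse of the hard Lefschetz isomorphism, and the main step is to show that it is rational.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statement of results}

Let $X$ be a smooth projective geometrically connected variety of dimension $d$ over $k=\mathbb F_q$, where $q$ is a power of an odd prime $p$, and let $L$ be an ample divisor on $X$. Fix $i$ with $d/2\le i\le d$ and put $j=2i-d$. Let $P_{2i}(X,t)$ be the factor of the zeta function attached to $H^{2i}$, and let $\rho$ be the multiplicity of its root $q^{-i}$. This is the order of the pole of $\zeta(X,s)$ at $s=i$. For a prime $\ell\ne p$, consider the statement
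\[
(T_\ell)\qquad \text{the image of $\CH^i(X)$ spans a subspace of dimension $\rho$ in $H^{2i}(X_{\bar k},\Q_\ell(i))$.}
\]
It is the Tate conjecture in codimension $i$ together with semisimplicity of Frobenius at the eigenvalue $1$. Our first result is the following.

\begin{theorem}\label{main}
If $(T_\ell)$ holds for one prime $\ell\ne p$, then it holds for all of them. In that case:
\begin{enumerate}[label=(\roman*)]
\item $\ell$-adic homological equivalence on $\CH^i(X)$ is independent of $\ell$, and the quotient $C^i(X)$ of $\CH^i(X)[1/p]$ by it is a free $\Z[1/p]$-module of rank $\rho$;
\item the group $\Br^i(X)$ of \S\ref{formula} is finite, and the special value formula \eqref{AT} holds.
\end{enumerate}
\end{theorem}

The first new case is that of one-cycles on a threefold, where the Tate conjecture for divisors is not assumed. There may then be too few cycles to intersect with. We use instead the pairing
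\begin{equation}\label{pairing}
\langle\alpha,\beta\rangle_\ell=\int_X (L^{-j}\alpha)\cdot\beta\in\Q_\ell,\qquad \alpha,\beta\in\CH^i(X),
\end{equation}
where $L^{-j}$ is the inverse of the hard Lefschetz isomorphism $L^j\colon H^{2d-2i}\to H^{2i}$. Our second result, from which the first is deduced, is unconditional.

\begin{theorem}\label{rational}
The number $\langle\alpha,\beta\rangle_\ell$ is rational and independent of $\ell$.
\end{theorem}

We do not prove the Tate conjecture, or the equivalent conjectures of Artin--Tate and Birch--Swinnerton-Dyer, for any new surface. We also say nothing about $p=2$ or about the power of $p$ in \eqref{AT}.

\subsection{History}
For divisors on a surface, Artin and Tate \cite[Theorem 5.2]{Ta66} showed that finiteness of one $\ell$-primary part of the Brauer group implies their formula up to a power of $p$. Milne \cite{Mi75} treated the $p$-part. The comparison with the conjecture of Birch--Swinnerton-Dyer is the subject of \cite{LRS}. The passage from one prime to another rests on the fact that intersection numbers are integers.

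In higher codimension the same argument works if the Tate conjecture is assumed in both codimensions $i$ and $d-i$; see \cite[Theorem 2.9]{Ta94} and \cite{Mi86}. In codimension at most $d/2$ this is no restriction, since multiplication by a power of $L$ supplies the complementary cycles. Above the middle one would need $L^{-j}$ to preserve algebraic classes. That is Grothendieck's standard conjecture of Lefschetz type, which is open.

Andr\'e \cite{An96,An06} adjoined the operators $L^{-j}$ formally and so defined motivated cycles. In characteristic zero their degrees are rational by comparison with singular cohomology. In characteristic $p$ they generate a subfield of $\Q_\ell$, and it is an open question in the literature whether this field is $\Q$; see also \cite{Mi20}. Theorem \ref{rational} says that over $\bar{\mathbb F}_p$, $p$ odd, it is. The closest earlier general result is that of Katz--Messing \cite{KM} on the K\"unneth projectors. The recently announced proofs of Milne's rationality conjecture and of the Tate conjecture for abelian varieties over finite fields \cite{OAI} concern varieties for which $L^{-j}$ was already known to be algebraic. We do not use them.

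\subsection{Our approach}
Modulo squares, the Artin--Tate formula reflects a fact of linear algebra: if an isometry $\varphi$ has no eigenvalue $\pm1$, the discriminant of the space is $\det(\varphi-\varphi^{-1})$ times a square (compare \cite{EJ}). When $\varphi$ is a Frobenius, this determinant is rational. The numbers \eqref{pairing} lie in a ring $R\subset\prod_{\ell\neq p}\Q_\ell$, and the proof that $R=\Q$ has three parts.

\begin{itemize}
\item (\S\ref{prep}) We express elements of $R$ through discriminants of hypersurfaces containing a given subvariety. These are rational up to squares.
\item (\S\S\ref{pencil}--\ref{squares}) We show that the square roots again lie in $R$, with bounds that are uniform in parameters.
\item (\S\ref{descent}) We iterate. This gives an infinite $2$-descent on a torus with finitely many integral points, and rationality follows.
\end{itemize}

Proposition \ref{transport} is a variant of Andr\'e's deformation principle in which one may not divide by nonzero scalars. Choosing a hypersurface section by Chebotarev's theorem is an idea found in \cite{De,Sch}. Lemma \ref{integral} is in the spirit of \cite{Ga}.

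\subsection*{Notations}
In \S\S\ref{prep}--\ref{descent}, varieties are smooth and projective over $\bar k$ unless we say otherwise. We put
\[H^*(X)=\prod_{\ell\ne p}H^*(X,\Q_\ell)\]
and omit Tate twists. A class is \emph{algebraic} if one cycle with rational coefficients represents all its components. The K\"unneth projectors are algebraic in this sense, and Betti numbers and characteristic polynomials of Frobenius do not depend on $\ell$ \cite{KM}. On middle cohomology we write $(u,u')=\int uu'$. The order of a finite group $G$ is $[G]$.

\subsection{The special value formula}\label{formula}
Let $M_\ell$ and $M'_\ell$ be the quotients of $H^{2i}(X_{\bar k},\Z_\ell(i))$ and $H^{2d-2i}(X_{\bar k},\Z_\ell(d-i))$ by their torsion. Let $K_\ell\subset M_\ell$ and $K'_\ell\subset M'_\ell$ be the invariants of the Frobenius $\varphi$. Put
\[
\Br^i(X)=\bigoplus_{\ell\ne p}\operatorname{Coker}\Bigl(\CH^i(X)\otimes\Q_\ell/\Z_\ell\to (M_\ell\otimes\Q_\ell/\Z_\ell)^{\varphi}\Bigr).
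\]
Assume $(T_\ell)$. Let $\Delta$ be the determinant of \eqref{pairing} on a basis of $C^i(X)$, and set
\[
h=\prod_{\ell\neq p}\,[K_\ell/L^jK'_\ell],\qquad c=\prod_{\ell\neq p}\,[K_\ell/(C^i(X)\otimes\Z_\ell)].
\]
Theorem \ref{main}(ii) asserts that these products are finite and that, for some $\nu\in\Z$,
\begin{equation}\label{AT}
P^*:=\lim_{t\to q^{-i}}\frac{P_{2i}(X,t)}{(1-q^it)^{\rho}}=[\Br^i(X)]\cdot|\Delta|\cdot\frac{h}{c^2}\cdot p^{\nu}.
\end{equation}
For divisors on a surface with torsion-free cohomology, $\Br^1(X)$ is the prime-to-$p$ part of the Brauer group and $h=c=1$. Then \eqref{AT} is the formula of Artin and Tate.

\section{Preparations}\label{prep}

\subsection{The ring $R$}
A \emph{triple} $(X,L,A)$ consists of a connected variety $X$ of dimension $2a+J$, with $a$ even and $J\ge1$, an ample $\Q$-divisor $L$, and an algebraic class $A$ of dimension $a$ with $LA=0$. Put
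\[\sigma(L,A)=\int_X A\cdot L^{-J}A.\]
The product $(X_1\times X_2,L_1+L_2,A_1\otimes A_2)$ of two triples is a triple, with invariant $\sigma_1\sigma_2/\binom{J_1+J_2}{J_1}$.

Let $Y$ be connected of dimension $n\geq1$, with an ample class $L$. Put $H^-=\bigoplus_{2r<n}H^{2r}(Y)$ and $H^+=\bigoplus_{2r>n}H^{2r}(Y)$, both of rank $b$, say. The hard Lefschetz isomorphism $\lambda\colon H^-\to H^+$ is an algebraic element of $H^+\otimes H^+$. Hence
\[A_Y=\wedge^b\lambda\in\wedge^bH^+\otimes\wedge^bH^+\subset H^*(Y^{2b})\]
is algebraic. We polarize $Y^{2b}$ by the sum of the pull-backs of $L$.

\begin{lemma}\label{det}
The class $A_Y$ defines a triple with $\sigma\in\Q_{>0}$, and $\lambda^{-1}\otimes A_Y$ is algebraic.
\end{lemma}

\begin{proof}
Here $a=\sum_{2r<n}2r\,b_{2r}(Y)$ is even. Consider the Lefschetz action of $\mathfrak{sl}_2$ on the even cohomology of $Y$. The raising operator is nilpotent on $H^+$, so it kills $\wedge^bH^+$. Thus $LA_Y=0$. In the same way $A'=\wedge^b\lambda^{-1}$ is a lowest weight vector, so $L^JA'/J!$ is its image under the Weyl element. On each Lefschetz component of $H^-$, the Weyl element is $\lambda$ times a nonzero rational number. Hence $L^JA'=J!\,\kappa^2A_Y$ with $\kappa\in\Q^\times$. As $\int A'A_Y\in\Q_{>0}$, we get $\sigma\in\Q_{>0}$.

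Tensoring with the identity element of $H^-\otimes H^+$ and antisymmetrizing is an algebraic map $\wedge^{b-1}H^+\to H^-\otimes\wedge^bH^+$. Apply it to both factors of $\wedge^{b-1}\lambda$. By Cramer's rule the result is a nonzero rational multiple of $\lambda^{-1}\otimes A_Y$.
\end{proof}

A \emph{determinant triple} is a finite product of such triples, one of which comes from $Y=\PP^3$. It has $\sigma\in\Q_{>0}$ and $a\ge2$. Exchanging the first two factors of $(\PP^3)^4$ gives an involution that fixes $L$ and sends $A$ to $-A$.

\begin{definition}
A class $u\in H^{2r}(X)$ is \emph{motivated} if $u\otimes A$ is algebraic for the class $A$ of some determinant triple. Let $R\subset\prod_{\ell\ne p}\Q_\ell$ be the ring of motivated classes on a point, and put
\[U=\Q_{>0}\cdot(R^\times)^2\subset R^\times.\]
\end{definition}

Motivated classes are stable under sums, products, pull-backs and push-forwards. By Lemma \ref{det} they are stable under inverse Lefschetz operators. So Theorem \ref{rational} follows once we know that $R=\Q$.

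\subsection{Smooth cycles, covers and blow-ups}
The next lemma is essentially due to Kleiman \cite{Kl}.

\begin{lemma}\label{smooth}
Let $X$ be connected of dimension $2a+J$ with $a,J\ge1$, let $H$ be very ample, and let $z$ be an algebraic class of dimension $a$. There is a smooth connected subvariety of class $eH^{a+J}+Nz$, with $e\in\Q$ and $N\in\Z\setminus\{0\}$.
\end{lemma}

\begin{proof}
Put $r=a+J$. A nonzero multiple of $z$ is the Chern character of an element of $K_0(X)$. Such an element is the class of a vector bundle plus a combination of powers of $\cO(H)$. After adding trivial summands and twisting, we get a bundle $\mathcal F$ of rank $f\ge r$, with $\mathcal F(-H)$ globally generated and $c_r(\mathcal F)=eH^r+Nz$.

A general section of $\mathcal F\boxtimes\cO(1)$ on $X\times\PP^{f-r}$ has a smooth zero locus $Z$ of dimension $a$, since the sections generate $1$-jets. The bundle is ample, so an affine-space bundle over the complement of $Z$ is an affine variety. By Artin vanishing, $Z$ is nonempty and connected. The map $\cO^{f-r+1}\to\mathcal F$ nowhere has a kernel of dimension $2$, because $2(r+1)>\dim X$. So $Z$ embeds in $X$, with class $c_r(\mathcal F)$.
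\end{proof}

We also need a form of the covering trick of Bloch--Gieseker \cite{BG}.

\begin{lemma}\label{cover}
Let $X$ be connected, $D$ an ample $\Q$-divisor, and $Z_1,\dots,Z_s$ smooth connected subvarieties of positive dimension. There are a finite cover $\pi\colon X'\to X$, with $X'$ connected, and a very ample $M$ on $X'$, such that $\pi^*D=2M$, $\pi$ is transversal to each $Z_l$, and each $\pi^{-1}Z_l$ is connected.
\end{lemma}

\begin{proof}
Embed $X\subset\PP^N$ by $eD/2$ for a suitable integer $e$. Let $\pi$ be a general endomorphism of $\PP^N$ given by forms of degree $e$, and take $X'=\pi^{-1}X$, $M=\cO(1)$. Failure of transversality to a smooth subvariety at a given point is a condition of codimension at least $N+1$ on $1$-jets. So $\pi$ is transversal to $X$ and to the $Z_l$. The inverse image of an irreducible subvariety of positive dimension under $\pi$ is connected by \cite{FH}.
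\end{proof}

\begin{lemma}\label{blowup}
Let $\dim X=2a+J$ with $a,J\geq 1$, and let $L$ be a $\Q$-divisor. Let $\pi\colon\tilde X\to X$ be the blow-up of disjoint smooth connected subvarieties $Z_k$ of dimension $a$, with exceptional divisor $E$. Let $P_k$ be a linear $\PP^a$ in a fibre over $Z_k$, and put
\[t_k=\int_{Z_k}c(N_{Z_k/X})(1+L)^{-J}\in\Q.\]
There are algebraic classes $e_k\in H^{2a}(\tilde X)$, supported over $Z_k$, such that $\int e_kP_k=-1$ and, for $u\in H^{2a}(X)$,
\begin{align*}
(L-E)^Je_k&=\pi^*Z_k-t_kP_k,\\
(L-E)^J\pi^*u&=\pi^*(L^Ju)-\sum_k\Bigl(\int_{Z_k}u\Bigr)P_k.
\end{align*}
\end{lemma}

\begin{proof}
Put $\xi=-E|_E$. The second formula holds because $u|_{Z_k}$ has top degree. By the key formula for blow-ups, $\pi^*Z_k$ is the push-forward of $\sum_rc_r(N_{Z_k/X})\xi^{a+J-1-r}$. Divide this polynomial in $\xi$ by $(\xi+L)^J$. For reasons of dimension the remainder is $t_k\cdot\pt\cdot\xi^{J-1}$. The quotient is monic of degree $a-1$, and we let $e_k$ be its push-forward.
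\end{proof}

\subsection{Hypersurfaces through a subvariety}
Let $Y$ be connected of dimension $2m+1\ge3$, with $L$ very ample. For a smooth $S\in|L|$, let $V(S)\subset H^{2m}(S)$ be the orthogonal complement of $H^{2m}(Y)$, and let $b$ be its rank. If $\gamma\colon S\to Y$ is the inclusion, the projector onto $V(S)$ is $1-\gamma^*L^{-1}\gamma_*$. It is motivated.

Let $Z$ be a disjoint union of $n\ge0$ smooth connected subvarieties $Z_k$ of dimension $m$. Call $Z$ \emph{admissible} if $n\equiv b\pmod 2$ and $L=L_1+2M$, where $M$ is very ample and both $\cO(L_1)$ and $I_Z(L_1)$ are globally generated.

In this case $L-E$ is very ample on the blow-up $\tilde Y$ of $Z$. Both $|L|$ and $|L-E|$ separate $2$-jets at a general point, so they define Lefschetz embeddings \cite[XVII]{SGA7}. A general $S\in|L|$ containing $Z$ is smooth, since $N_{Z/Y}^\vee(L)$ has rank $m+1>\dim Z$ and is generated by $H^0(I_Z(L))$. The projections $Z_k^V$ of the $Z_k$ to $V(S)$ have Gram matrix
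\begin{equation}\label{gram}
G(Z)=\Bigl(t_k\delta_{kl}-\int_YZ_k\cdot L^{-1}Z_l\Bigr)_{k,l},\qquad t_k=\int_{Z_k}\frac{c(N_{Z_k/Y})}{1+L}.
\end{equation}

\begin{lemma}\label{frob}
Let $Z$ be admissible.
\begin{enumerate}[label=(\roman*)]
\item The matrix $G(Z)$ is invertible over $R$. In particular $n\le b$, and $V(S)$ is the orthogonal sum of the span of the $Z_k^V$ and a space $V'$ of even rank $b-n$.
\item There is a smooth $S\supset Z$ in $|L|$, defined over a finite field containing any given one, whose Frobenius $\varphi$ has no eigenvalue $\pm1$ on $V'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Apply Lemma \ref{blowup} with $J=1$, and put $v_k=\pi^*L^{-1}Z_k-e_k$. Then $(L-E)v_k=\sum_lG_{kl}P_l$ and $\int v_kP_l=\delta_{kl}$. So $G(Z)$ has the inverse $\bigl(\int P_k\cdot(L-E)^{-1}P_l\bigr)$, whose entries lie in $R$.

(ii) We may assume that $V'\ne0$. By the blow-up formula, Frobenius has the same characteristic polynomial on $V'$ as on the vanishing cohomology of the strict transform $\tilde S\subset\tilde Y$. This polynomial does not depend on $\ell$, so fix one $\ell$, and take a general Lefschetz pencil in $|L-E|$.

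As $p$ is odd, the geometric monodromy group is either open in the orthogonal group, or the Weyl group of an irreducible root system of type $A$, $D$ or $E$ in its reflection representation \cite[4.4.1, 4.4.9]{De}. Since the rank is even, it contains an element without eigenvalue $\pm1$. This is clear in the open case. For $A_{2r}$, $E_6$ and $E_8$ take a Coxeter element. For $D_{2r}$ take the product of negative cycles of lengths $2$ and $2r-2$. The condition is open and invariant under conjugation, so Chebotarev's theorem provides $S$.
\end{proof}

\subsection{Integrality}

\begin{lemma}\label{integral}
Let $X$ be connected of dimension $d$, let $L$ be ample, and let $z\in H^{d+j}(X)$ be algebraic, $j\geq0$. For almost all $\ell$, the class $L^{-j}z$ pairs integrally with $H^{d+j}(X,\Z_\ell)$. Consequently each element of $R$ lies in $\Z_\ell$ for almost all $\ell$.
\end{lemma}

\begin{proof}
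The case $j=0$ is trivial. Replacing $X$ by $Y=X\times\PP^{j-1}$ and pulling back the classes changes the pairing only by a sign, so we may assume $j=1$ and $\dim Y=2m+1$. Curves being trivial, assume $m\ge1$. After scaling, $L=3M$ with $M$ very ample. According to the parity of $b$, either $Z=\emptyset$ or a smooth complete intersection $Z$ of members of $|M|$ is admissible. In the second case $Z^V$ is algebraic with nonzero rational square.

Choose $S$ as in Lemma \ref{frob}, over a field of definition of $z$. Let $Q\in\Q[t]$ be the multiple of the characteristic polynomial of $\varphi|V'$ with $Q(1)=1$. By weak Lefschetz, $\gamma_*\colon H^{2m}(S,\Z_\ell)\to H^{2m+2}(Y,\Z_\ell)$ is onto. So for almost all $\ell$ we have $z=\gamma_*\zeta=\gamma_*Q(\varphi)\zeta$ with $\zeta$ integral. Removing from $Q(\varphi)\zeta$ its component along $Z^V$ leaves $\gamma^*L^{-1}z$. This class is therefore integral for almost all $\ell$. The surjectivity of $\gamma_*$ now gives the first claim.

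For $g\in R$, choose a determinant triple with $gA$ algebraic and take $z=gA$. Then $\sigma g^2$ is integral for almost all $\ell$, and $\sigma\in\Q^\times$.
\end{proof}

\section{Moving the determinant in a pencil}\label{pencil}

\begin{proposition}\label{transport}
Let $S_0,S_1$ be smooth members of a Lefschetz pencil in $|L|$ on $Y$, where $\dim Y=2m+1\geq3$ and $b\ge3$. Let $\alpha\in\wedge^bV(S_0)\subset H^{2mb}(S_0^b)$ be motivated, with $(\alpha,\alpha)\in R^\times$. Then there is a motivated $\alpha_1\in\wedge^bV(S_1)$ with $(\alpha_1,\alpha_1)=(\alpha,\alpha)$.
\end{proposition}

\begin{proof}
In Steps 1 and 2 we work with one $\ell$ at a time.

\emph{Step 1. A semistable model.}
The monodromy on $V$ is tame and absolutely irreducible, and the local monodromies are reflections \cite[\S\S4.2--4.4]{De}. Let $B\to\PP^1$ be the double cover defined by $\det V$. It is branched exactly at the critical values, so $V$ extends to a lisse sheaf $\cV$ on $B$ with trivial determinant. A reflection has trace $b-2\ne0$, so $V\not\cong V\otimes\det V$. Hence $\cV$ is absolutely irreducible.

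Let $\cY$ be the blow-up of $Y\times B$ at the nodes of the singular members, with exceptional divisor $E$. Let $\gamma\colon\cS\hookrightarrow\cY$ be the strict transform of the family, and $f\colon\cS\to B$ the projection. With $F$ the class of a fibre, $\cS$ is a smooth divisor of class $\cL=L+2F-2E$. Over a branch point $x$ the fibre is $\tilde S\cup Q$. Here $\tilde S$ is the blow-up of the nodal member, $Q$ is a smooth quadric, and they cross along a quadric $D$ of dimension $2m-1$.

For such $x$, let $V_x\subset H^{2m}(\tilde S)\oplus H^{2m}(Q)$ be the orthogonal complement of three nondegenerate, mutually orthogonal subspaces: $H^{2m}(Y)$, the line spanned by $D^m$ on $\tilde S$, and the line spanned by $D^m$ on $Q$. The projector onto $V_x$ is motivated. The vanishing cycle is nonzero, so $b_{2m}(\tilde S)=b_{2m}(S_0)$ and $V_x$ has rank $b$. Its elements restrict to zero on $D$, and $H^{2m-1}(D)=0$. So $V_x\subset H^{2m}(\tilde S\cup Q)$.

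Specialization preserves the pairings, and so maps $V_x$ isometrically onto the nearby $V$. We obtain a map $\cV\to R^{2m}f_*\Q_\ell$ with stalk $V_x$ at $x$. For a smooth fibre $S_x$ we also write $V_x=V(S_x)$.

\emph{Step 2. A class $\iota$ with $\cL\iota=\lambda F\iota$.}
For $s\ne2m$ the sheaf $R^sf_*\Q_\ell$ is generically constant, so $H^2(B,\cV\otimes R^sf_*\Q_\ell)=0$. Identify $\cV$ with its dual. By the Leray spectral sequence, the map of Step 1 lifts to a class $\iota\in H^{2m}(\cS,\cV)$.

Put $\tau=\gamma_*\iota$. The class $\iota|_Q$ is primitive, so $\tau|_E=0$ and $\tau$ comes from $Y\times B$. Thus $\tau\in H^{2m+1}(Y)\otimes H^1(B,\cV)$. For $\theta\in H^{2m-1}(Y)\otimes H^1(B,\cV)$, the class $\gamma^*\theta$ vanishes on the fibres, and $\gamma_*\gamma^*\theta=L\theta$. Changing $\iota$ by such a class, we may assume that
\[\tau\in\Prim\otimes H^1(B,\cV),\qquad \Prim=\operatorname{Ker}(L\mid H^{2m+1}(Y)).\]

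Let $\Fil$ be the Leray filtration. A class $y\in\Prim$ vanishes on the smooth members, by weak Lefschetz. It vanishes on the nodal members too, because they have the same $H^{2m+1}$. So $\gamma^*y\in\Fil^1$, and $\cL\iota=\gamma^*\tau$ lies in $\Fil^2H^{2m+2}(\cS,\cV)$. This space is a quotient of the line $H^2(B,\cV\otimes\cV)$ and is spanned by $F\iota$. Hence
\begin{equation}\label{iota}\cL\iota=\lambda F\iota\quad\text{for some }\lambda\in\Q_\ell.\end{equation}

We compute $\lambda$ up to sign. Write $\{\ ,\ \}$ for cup product followed by the pairing on $\cV$. Then
\[\lambda b=\int_\cS\cL\{\iota,\iota\}=\int_\cY\{\tau,\tau\}.\]
The quotient $\Fil^1/\Fil^2$ of $H^{2m+1}(\cS)$ is the orthogonal sum of $\{H^1(B,\cV),\iota\}$ and $\gamma^*(H^{2m}(Y)\otimes H^1(B))$. For $y\in\Prim$, the class $\gamma^*y$ is orthogonal to the second summand. So it is congruent to $\{t(y),\iota\}$ for a linear map $t\colon\Prim\to H^1(B,\cV)$. By the projection formula, $\tau$ is the tensor corresponding to $\pm t$. Moreover $\int_\cS\gamma^*y\,\gamma^*y'=2\int_Yyy'$, so $t$ multiplies the pairings by $\pm2$. Therefore $\lambda b=\pm2\dim\Prim$. In particular, $\lambda^2$ is rational and independent of $\ell$.

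\emph{Step 3. The fibre power.}
By \cite[Proposition 2.1]{Ha}, blowing up the $b$-fold fibre power of $\cS/B$ repeatedly, with centres in the singular fibres, gives a strictly semistable family $W\to B$. Extend $\alpha$ to a section of the constant sheaf $\wedge^b\cV$, and contract it with $\prod_r\mathrm{pr}_r^*\iota$. Doing this for all $\ell$ gives a class $w\in H^{2mb}(W)$.

Let $w_x\in\wedge^bV_x$ be the value of the section at $x$. Then $w_x\otimes w_x$ is $(\alpha,\alpha)$ times the class of the orthogonal projector onto $\wedge^bV_x$. So it is motivated, for every $x\in B$. If $T$ is a component of the fibre $W_x$, then $w|_T$ is the pull-back of $w_x$ under a morphism to $S_x^b$ or to $(\tilde S\sqcup Q)^b$. Hence $w|_T\otimes w|_T$ is motivated.

There is an ample class $M$ on $W$ that is a multiple of $\sum_r\mathrm{pr}_r^*\cL$ plus a combination of components of fibres. By \eqref{iota}, $\mathrm{pr}_r^*\cL\cdot w=\lambda Fw$. So $Mw$ is a sum of push-forwards of classes $w|_T$, with coefficients whose squares are rational. As $\dim W=2mb+1$, we may apply $M^{-1}$. This gives a finite decomposition
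\[w=\sum_sv_s,\qquad\text{with each } v_s\otimes v_s\text{ motivated.}\]

\emph{Step 4. Conclusion.}
The class $Fw$ is the push-forward of $\alpha$, so it is motivated. Let $I\subset R$ be the ideal of all $\int vFw$ with $v\in H^{2mb}(W)$ motivated. Put $a_s=\int v_sFw$. Then $a_sv_s$ is motivated, so $a_s^2\in I$. Also $\sum_sa_s=(\alpha,\alpha)$ is a unit.

The ring obtained by adjoining the $a_s$ to $R$ is integral over $R$. If $I\ne R$, a prime of this ring lying over a maximal ideal containing $I$ would contain every $a_s$, and hence a unit. So $I=R$.

Choose a motivated $v$ with $\int vFw=1$, and let $x$ be a point with $S_x=S_1$. Then $(v|_{W_x},w_x)=1$. So $\alpha_1=w_x$ is the contraction of $w_x\otimes w_x$ with $v|_{W_x}$, and it is motivated.
\end{proof}

\section{Discriminants modulo squares}\label{squares}

\begin{proposition}\label{ratio}
If $Z$ and $Z'$ are admissible for $(Y,L)$ and $b\ge3$, then
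\[\det G(Z)/\det G(Z')\in U.\]
\end{proposition}

\begin{proof}
Choose $S\supset Z$ as in Lemma \ref{frob}. The operator $\psi=\varphi-\varphi^{-1}$ on $V(S)$ is motivated and skew. It kills the $Z_k^V$ and is invertible on $V'$. So it defines a motivated $\omega\in\wedge^2V'$. Put
\[\alpha=Z_1^V\wedge\dots\wedge Z_n^V\wedge\omega^{(b-n)/2}\in\wedge^bV(S).\]
The square of a Pfaffian is a determinant, so $(\alpha,\alpha)$ is a positive rational multiple of $\det G(Z)\cdot\det(\psi|V')$. The last factor is rational and independent of $\ell$. It is positive, because the eigenvalues of $\varphi|V'$ come in pairs $e^{\pm\sqrt{-1}\vartheta}$, each contributing $4\sin^2\vartheta$.

Define $\alpha'$ on $S'\supset Z'$ in the same way. A general $S''\in|L|$ spans Lefschetz pencils with $S$ and with $S'$. Proposition \ref{transport} gives motivated generators $\alpha_1,\alpha_1'$ of $\wedge^bV(S'')$ with the same squares as $\alpha,\alpha'$. Then $\alpha_1=y\alpha_1'$ with $y=(\alpha_1,\alpha_1')/(\alpha_1',\alpha_1')\in R$. Thus $(\alpha,\alpha)=y^2(\alpha',\alpha')$, and $y$ is a unit.
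\end{proof}

\begin{proposition}\label{key}
Let $(X,L,A)$ be triples in which $X$ and $A$ are fixed and $L$ varies within a compact subset of the real ample cone. Let $f_1,\dots,f_s\in R$. There is $\varepsilon>0$ such that
\[1-\sigma(L,A)\sum_l\nu_lf_l^2\in U\]
for all these $L$ and all rational $\nu_l\in[0,\varepsilon]$.
\end{proposition}

\begin{proof}
Multiplying by a fixed determinant triple, or scaling all the $L$ by a fixed integer, changes $\sigma$ by a fixed positive rational factor. So we may assume that $a\ge2$, that the $f_lA$ are algebraic, and that an involution of $X$ fixes every $L$ and sends $A$ to $-A$.

Fix an invariant very ample $H$, and put $\zeta=H^{a+J}$. Let $Z_0$ be a smooth complete intersection of class $\zeta$. By Lemma \ref{smooth} there are smooth connected $Z_l^\pm$ of classes $e_l\zeta\pm N_lf_lA$, exchanged by the involution. Choose a globally generated $L_1$ that makes the ideals of all these subvarieties globally generated. Let $h,h'$ be the hyperplane classes of $\PP^1,\PP^J$. For $0\le l\le s$, with $Z_0^\pm=Z_0$, put
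\[t_l=\int_{Z_l^\pm\times\PP^J}\frac{c(N_{Z_l^\pm/X})}{1+L+2h'}.\]
After scaling, every $L-L_1$ is ample, and $t_l$ has the sign $(-1)^{a+J}=(-1)^J$ of its leading term in $L$. The $|t_l|$ are then bounded above and away from zero, uniformly in $L$.

Now fix $L$, and let $\pi\colon X'\to X$ be given by Lemma \ref{cover} for $L-L_1$ and the $Z_l^\pm$. For a positive integer $\tau$ put
\[Y=X'\times\PP^1\times\PP^J,\qquad L_Y=\pi^*L+\tau h+2h'.\]
Thus $\dim Y=2m+1$ with $m=a+J$. For a class $z$ on $X$, write $z^\sharp=\pi^*z\times\pt\times\PP^J$. As $LA=0$, we have $(L+\tau h)^{J+1}L^{-J}A=(J+1)\tau hA$. Expanding $L_Y^{-1}$ in powers of $h'$ gives
\begin{equation}\label{AA}
\int_YA^\sharp\cdot L_Y^{-1}A^\sharp=\frac{(-2)^J\deg\pi}{(J+1)\tau}\,\sigma(L,A).
\end{equation}
The involution shows that $\int_Y\zeta^\sharp\cdot L_Y^{-1}A^\sharp=0$.

We may assume that some $\nu_l\neq0$. Define $n_1,\dots,n_s$ and $n_0$ by
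\[\nu_l=\frac{2^{J+1}N_l^2\,n_l}{(J+1)\tau|t_l|},\qquad \frac{n_0}{t_0}=\sum_{l\ge1}\frac{2n_le_l^2}{t_l}.\]
For $\tau$ sufficiently divisible, these are even nonnegative integers. Let $Z\subset Y$ consist of $n_l$ copies of $(Z_l^+)^\sharp$ and $n_l$ copies of $(Z_l^-)^\sharp$ for each $l\geq1$, all over distinct points of $\PP^1$. Let $Z'$ consist of $n_0$ such copies of $Z_0^\sharp$. If the rank $b$ for $(Y,L_Y)$ is odd, add one copy of $Z_0^\sharp$ to both.

If $\varepsilon$ is small, independently of $L$, and $\tau$ is large, then $Z$ and $Z'$ have at most $\tau-2$ components. Their ideals are then globally generated after twisting by $\pi^*L_1+(\tau-2)h$. So both are admissible, and $b\geq4$ by Lemma \ref{frob}(i).

The classes of all components lie in the span of the orthogonal vectors $\zeta^\sharp$ and $A^\sharp$. The cross terms of $Z_l^+$ and $Z_l^-$ cancel. The numbers $t_k$ in \eqref{gram} are the $t_l\deg\pi$. So \eqref{gram} and \eqref{AA} give
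\[\det G(Z)=r\,u\,\Bigl(1-\sigma(L,A)\sum_l\nu_lf_l^2\Bigr),\qquad \det G(Z')=r'u.\]
Here $r,r'\in\Q^\times$ are the products of the $t_k$, and they have the same sign. The factor $u$ is contributed by $\zeta^\sharp$, and it is the same in both formulas by the choice of $n_0$. Now apply Proposition \ref{ratio}.
\end{proof}

The bound $\varepsilon$ depends on the $f_l$. For the descent we need a range of parameters that does not.

\begin{proposition}\label{uniform}
To each $g\in R$ one can attach a number $\mu(g)>0$ and a dense set $I(g)$ of rational numbers in $(0,\mu(g))$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item One has $1-\mu g^2\in U$ for all rational $\mu\in[0,\mu(g))$.
\item Given $g_1,\dots,g_r,f_1,\dots,f_s\in R$ and compact intervals $C_k\subset(0,\mu(g_k))$, there is $\varepsilon>0$ such that
\[\prod_k(1-\mu_kg_k^2)-\sum_l\nu_lf_l^2\in U\]
for all $\mu_k\in I(g_k)\cap C_k$ and all rational $\nu_l\in[0,\varepsilon]$.
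\end{enumerate}
\end{proposition}

\begin{proof}
Choose a determinant triple $(X,H,A)$ with $H$ very ample and $gA$ algebraic. Proposition \ref{key} gives (i) for any sufficiently small $\mu(g)$.

Let $\tilde X$ be the blow-up of a smooth connected $Z$ of class $eH^{a+J}+NgA$. Apply Lemma \ref{blowup} with $L=xH$, for a large rational number $x$. Denote its constant by $t$ and its class by $e_Z$. Put
\[\sigma=\sigma(L,A),\quad \kappa=e^2x^{-J}\!\int_X H^{2a+J},\quad \lambda=\frac{Ng\sigma}{t-\kappa},\quad \mu=\frac{N^2\sigma}{t-\kappa}.\]
The class $u=(1-\mu g^2)L^{-J}A+\lambda L^{-J}Z$ satisfies $\int_Zu=\lambda t$ and $\int_XuA=\sigma$. Hence
\[(L-E)^J(\pi^*u-\lambda e_Z)=(1-\mu g^2)\,\pi^*A.\]
Also $A|_Z=0$ for reasons of degree. So $(\tilde X,L-E,\pi^*A)$ is a triple, with invariant $\sigma/(1-\mu g^2)$.

The number $\mu$ is a rational function of $x$ with rational coefficients. As $a$ is even, it is positive for large $x$, and it decreases to $0$. Take $\mu(g)$ small, and let $I(g)$ be the set of its values below $\mu(g)$ at large rational $x$. When $\mu$ stays in a compact interval, so does $x$. Applying Proposition \ref{key} to the product of these triples for $g_1,\dots,g_r$ gives
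\[1-\frac{\sum_l\nu_lf_l^2}{\prod_k(1-\mu_kg_k^2)}\in U\]
for uniformly small $\nu_l$. Together with (i), this proves (ii).
\end{proof}

\section{Proof of Theorem \ref{rational}}\label{descent}

Let $K=\Q(\delta)\subset\mathbb C$ be an imaginary quadratic field, with $\delta^2=-D$. For a $\Q$-algebra $R'$ put $T(R')=\{w\in R'\otimes K: w\bar w=1\}$.

Let $x\in R$. Replacing $x$ by a rational multiple rescales the data of Proposition \ref{uniform}, so we may assume that $\mu(x)>2$. Then $1-x^2$ is a unit, and $y=x/(1-x)$ lies in $R$. Let $\eta>0$ be rational with $D^2\eta^4<\mu(y^2)$. Then $1+D\eta^2y^2$ divides the unit $1-D^2\eta^4y^4$. So we may define
\[z=\frac{1+\delta\eta y}{1-\delta\eta y}\in T(R).\]

\begin{proposition}\label{divisible}
For every $n\geq 0$ one has $z\in T(\Q)\cdot T(R)^{2^n}$.
\end{proposition}

\begin{proof}
Suppose that $z=\varrho w^N$ with $\varrho\in T(\Q)$, $w\in T(R)$ and $N\ge1$. We show that $w\in T(\Q)\cdot T(R)^2$; induction then gives the result. For $a\in\mathbb C$ put
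\[F_a=(w-a)(\bar w-\bar a)\in R\otimes\R.\]

\emph{Step 1. It suffices to find $\theta\in T(\Q)$ with $F_\theta\in U$.}
Suppose that $F_\theta=ru^2$ with $r\in\Q_{>0}$ and $u\in R^\times$. Then $r$ is a local norm from $K$ at every place other than $p$. By the product formula and Hasse's norm theorem, $r=\beta\bar\beta$ for some $\beta\in K$. The element $(w-\theta)/(\beta u)$ lies in $T(R)$, and its square is $-\theta w\bar\beta/\beta$.

Choose $\theta_*\in\mathbb C$ with $\varrho\theta_*^N=-1$. We will prove the following claim.
\begin{quote}
Each point $a_*$ of the segment $[0,\theta_*]$ has a neighbourhood in which the $F_a$, $a\in K$, are units with one and the same class in $R^\times/U$.
\end{quote}
This suffices, because $F_0=1$, $K$ is dense in $\mathbb C$, and $T(\Q)$ is dense in the unit circle.

\emph{Step 2. Reduction of the claim to polynomials in one variable.}
Write $\varrho a_*^N=-t$ with $0\le t\le1$, and put
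\[q_t(\mathsf X)=(1+t)^2(1-\mathsf X)^2+D\eta^2(1-t)^2\mathsf X^2.\]
Taking norms in $z+t=\varrho(w^N-a_*^N)$ gives the following identity in $R\otimes\R$:
\begin{equation}\label{factor}
q_t(x)=F_{a_*}\cdot q_0(x)\cdot\Bigl|\sum_{r=0}^{N-1}a_*^{r}w^{N-1-r}\Bigr|^2.
\end{equation}

Let $\mathcal E$ be the $\Q$-vector space of formal sums $\sum c_{rs}\mathsf X^r\mathsf W^s$ with $0\le r\le8$, $|s|\le2N$ and $c_{r,-s}=\bar c_{rs}\in K$. Evaluation at $(x,w)$ maps $\mathcal E$ onto a finite-dimensional subspace $\bar{\mathcal E}\subset R$. Call a real polynomial $\Pi(\mathsf X)$ of degree at most $8$ \emph{good} if every element of $\mathcal E$ close enough to $\Pi$ in $\mathcal E\otimes\R$ evaluates into $U$. In that case every element of $\bar{\mathcal E}$ close enough to $\Pi(x)$ lies in $U$.

Suppose that a good $\Pi$ is divisible by $q_t$. By \eqref{factor}, $\Pi(x)=F_{a_*}G(x,w)$, where $G\in\mathcal E\otimes\R$ has degree less than $N$ in $\mathsf W^{\pm1}$. Fix $G'\in\mathcal E$ of the same shape and close to $G$. Then $F_aG'(x,w)\in U$ for all $a\in K$ close to $a_*$, which proves the claim.

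\emph{Step 3. Construction of $\Pi$.}
Let $P(\mathsf X)$ be strictly positive on $\R$ and of degree $8$. It has a positive definite Gram matrix with respect to $1,\mathsf X,\dots,\mathsf X^4$. Writing $\mathsf W=e^{\sqrt{-1}\vartheta}$, the constant
\[1=\frac1{N+1}\sum_{s=0}^N(\cos^2s\vartheta+\sin^2s\vartheta)\]
has a positive definite Gram matrix on the trigonometric polynomials of degree at most $N$. Take the tensor product of the two matrices. It follows that $P$ is an interior point, in $\mathcal E\otimes\R$, of the cone spanned by finitely many squares $f_l^2$ with $f_l,f_l^2\in\mathcal E$. So for small $\epsilon>0$, each element of $\mathcal E$ close enough to $\epsilon P$ equals $\sum\nu_lf_l^2$ with rational $\nu_l\geq0$ of size $O(\epsilon)$.

If $t<1$, then $q_t$ is proportional to $(1-\mathsf X)^2+\kappa\mathsf X^2$ with $0<\kappa\le D\eta^2$. Put
\[\Pi=(1-\mathsf X)^4-\kappa^2\mathsf X^4-\epsilon\,q_t(\mathsf X)(1+\mathsf X^2)^3.\]
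This is divisible by $q_t$. Apply Proposition \ref{uniform}(ii) to $g_1=y^2$, an interval around $\kappa^2$, and the elements $f_l(x,w)/(1-x)^2$. As $I(y^2)$ is dense, $\Pi$ is good for small $\epsilon$.

If $t=1$, then $q_t=4(1-\mathsf X)^2$. Put
\[\Pi=Q(\mathsf X^2)(1-2\mathsf X^2)-\epsilon(1+\mathsf X^4)^2,\]
where $Q$ is the unique polynomial of degree at most $2$ with $Q(0)=1$ for which $\Pi(1)=\Pi'(1)=0$. As $\epsilon\to0$, $Q(\mathsf Y)$ tends to $(1-\mathsf Y)^2$. Moreover $Q(1)=-4\epsilon<0$. So $Q=(1-m_1\mathsf Y)(1-m_2\mathsf Y)$ with real $m_1,m_2$ near $1$. Apply Proposition \ref{uniform}(ii) to $g_1=g_2=g_3=x$ and fixed intervals around $1$, $1$ and $2$. Again $\Pi$ is good for small $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rational}]
Take $K$ in which $p$ is inert, with class number $h_K$. By Lemma \ref{integral}, each $w\in T(R)$ is an id\`ele of $K$ away from $p$ and $\infty$. Its fractional ideal $\mathfrak a$ satisfies $\mathfrak a\bar{\mathfrak a}=1$. If $\mathfrak a^{h_K}=(\beta)$, then $\beta/\bar\beta$ generates $\mathfrak a^{2h_K}$. So $w^{2h_K}$ is an element of $T(\Q)$ times a \emph{unit}, by which we mean an element of $T(R)$ with trivial ideal.

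Write $z^{2h_K}=\varrho u$ in this way. By Proposition \ref{divisible}, for each $n$ we have $u=\varrho_nu_n^{2^n}$ with $u_n$ a unit and $\varrho_n\in T(\Q)$. The element $\varrho_n$ has valuation zero away from $p$. It has valuation zero at $p$ too, since $p$ is inert and $\varrho_n$ has norm one. So $\varrho_n^{12}=1$. As $p\neq2$, we may look at the $2$-adic component: $u_2^{12}$ is a $2^n$-th power in $(\cO_K\otimes\Z_2)^\times$ for every $n$. Hence $u_2$ is a root of unity.

It follows that $z_2$, and therefore $x_2$, is algebraic over $\Q$.

Suppose next that $x_2=0$. Then $z_2=1$, so $\varrho$ is a root of unity and $z$ is a unit. Given $\ell\ne p$, choose $K$ so that moreover $\ell$ splits. Then $(1+\delta\eta y_\ell)/(1-\delta\eta y_\ell)\in\Z_\ell^\times$ for all small rational $\eta>0$. These $\eta$ are dense in $\Q_\ell$, so $y_\ell=0$. Thus $x=0$.

So the projection $R\to\Q_2$ is injective, and its image is algebraic over $\Q$. Each $x\in R$ is therefore a root of an irreducible polynomial over $\Q$. This polynomial has a root in $\Q_\ell$ for all $\ell\ne p$, so it is linear by Chebotarev's theorem. Hence $R=\Q$.
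\end{proof}

\section{Proof of Theorem \ref{main}}

We return to the notation of the introduction.

\begin{proof}[Proof of Theorem \ref{main}]
Let $W_\ell\subset H^{2i}(X_{\bar k},\Q_\ell(i))$ be the generalized eigenspace of $\varphi$ for the eigenvalue $1$. It has dimension $\rho$ for every $\ell$. The form $\int(L^{-j}u)u'$ is nondegenerate and $\varphi$-invariant, so it is nondegenerate on $W_\ell$.

Suppose that cycles $z_1,\dots,z_\rho$ give a basis of $W_\ell$ for one $\ell$. Their Gram matrix is invertible. By Theorem \ref{rational} it is a rational matrix, the same for all $\ell$. So the $z_r$ give a basis of $W_\ell$ for all $\ell$, which is $(T_\ell)$.

The coordinates of any cycle $z$ in this basis are determined by the numbers $\langle z_r,z\rangle_\ell$. So they are rational and independent of $\ell$. In particular homological equivalence is independent of $\ell$, and $C^i(X)$ embeds in $\bigoplus_r\Q z_r$.

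By Poincar\'e duality, $M'_\ell$ is the dual of $M_\ell$. By Lemma \ref{integral}, for almost all $\ell$ the classes $L^{-j}z_r$ lie in $K'_\ell$. The determinant of the Gram matrix is also a unit for almost all $\ell$. For these $\ell$, the $z_r$ form a basis of $K_\ell$ and the $L^{-j}z_r$ form a basis of $K'_\ell$. Since $C^i(X)\subset K_\ell$ for every $\ell\ne p$, its elements have bounded denominators away from $p$. This proves (i). It also shows that the products defining $h$ and $c$ are finite.

For (ii), put $M_{\ell,\varphi}=M_\ell/(\varphi-1)M_\ell$. As $\varphi$ is the identity on $W_\ell$, the map $K_\ell\to M_{\ell,\varphi}$ is injective. Its cokernel is that of $\varphi-1$ on $M_\ell/K_\ell$, of order $|P^*|_\ell^{-1}$. The torsion-free quotient of $M_{\ell,\varphi}$ is the dual of $K'_\ell$. By the snake lemma, its torsion subgroup is
\[(M_\ell\otimes\Q_\ell/\Z_\ell)^\varphi/(K_\ell\otimes\Q_\ell/\Z_\ell),\]
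and by $(T_\ell)$ this is the $\ell$-primary part $\Br^i(X)(\ell)$. Let $\Delta_\ell$ be the determinant of the pairing $K_\ell\times K'_\ell\to\Z_\ell$. Then
\[|P^*|_\ell^{-1}=[\Br^i(X)(\ell)]\cdot|\Delta_\ell|_\ell^{-1},\qquad |\Delta_\ell|_\ell=|\Delta\,h/c^2|_\ell.\]
Both $P^*$ and $\Delta h/c^2$ are nonzero rational numbers. So $\Br^i(X)(\ell)$ is finite for all $\ell\ne p$, and zero for almost all $\ell$. Since $P^*>0$ by the Riemann hypothesis, \eqref{AT} follows.
\end{proof}

\begin{corollary}
If $\zeta(X,s)$ has a pole of order at most two at $s=i$, then $\ell$-adic homological equivalence on $\CH^i(X)$ is independent of $\ell\neq p$.
\end{corollary}

\begin{proof}
If $(T_\ell)$ holds for some $\ell$, apply Theorem \ref{main}. Otherwise, for every $\ell$ all cycle classes are multiples of $L^i$. A cycle is then homologically trivial exactly when it has degree zero.
\end{proof}

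\end{document}
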